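# The anticyclotomic μ-invariant of an imaginary quadratic field is zero

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be an imaginary quadratic field, $p$ a prime, and $K=\bigcup K_n$ the anticyclotomic $\mathbb Z_p$-extension of $k$. Write $\Gamma=\mathrm{Gal}(K/k)$, $h_n$ for the class number of $K_n$, and $A_n$ for its $p$-class group. By Iwasawa's theorem, $v_p(h_n)=\mu p^n+\lambda n+\nu$ for large $n$.

### Previous results

Gras [G1, Result G], following Greenberg and Gerth, proves the following criterion. If $p$ is odd, non-split in $k$ and totally ramified in $K/k$, then $\lambda=\mu=0$ if and only if $A_0$ capitulates in $K$. He proves capitulation when $K/k$ is totally ramified, $A_0\cong\mathbb Z/p$ and $A_1\cong(\mathbb Z/p)^2$ [G1, Result F]. In his conclusion he conjectures that $\mu=0$ and $\lambda\in\{0,1\}$. Kundu and Washington [KW] also conjecture that $\mu=0$ whenever $p$ is non-split.

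The vanishing of $\mu$ was known under restrictions.

* It holds if $p$ is odd and non-split and $K$ contains the $p$-Hilbert class field (Fujii [F]).
* It holds if $p\nmid 2h_0$ and the cyclotomic $\lambda$-invariant is at most $2$ (Sands [Sa], with extensions in [F]). Other split cases appear in [G2].
* If $p$ splits and $p\nmid h_0$, all but finitely many $\mathbb Z_p$-extensions of $k$ have $\mu=0$ (Ozaki [O]). This does not decide the case of $K$; see [G3].

For split $p$ there is also an approach through Katz's $p$-adic $L$-function, Hida's theorem [H] and the main conjecture. I claim no priority in the cases it covers. It does not apply to non-split $p$.

For a prime $r\ne p$, Kundu and Lei [KL] show that $v_r(h_n)$ stabilises under hypotheses which include that $h_0=1$ and that $p,r\geq5$ both split in $k$.

### New results

**Theorem A.** *Let $k$ be any imaginary quadratic field and $p$ any prime.*

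1. *The invariant $\mu$ of $K/k$ is zero.*
2. *For every prime $r\neq p$, $v_r(h_n)$ is constant for large $n$.*

These are the anticyclotomic analogues, over $k$, of the theorems of Ferrero–Washington and Washington. Part 1 proves the conjecture of Gras and Kundu–Washington on $\mu$, with no hypothesis on capitulation, splitting, ramification or class number. It also gives a sharper form of Gras's criterion, without total ramification.

**Theorem B.** *The group $A_\infty=\varinjlim A_n$ is isomorphic to $(\mathbb Q_p/\mathbb Z_p)^\lambda$. If $p$ is odd and non-split in $k$, the image of $A_0$ in $A_\infty$ is $A_\infty^\Gamma$. In that case the quotient of $A_0$ by the capitulating classes has rank at most $\lambda$, and it is trivial if and only if $\lambda=0$.*

Generalising Ozaki, Gras [G2] later showed that $\lambda$ is large under certain hypotheses on the Hilbert class field. We show unconditionally that no bound on $\lambda$ exists.

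**Theorem C.** *For every odd prime $p$ and every $N\ge1$, there are infinitely many $k$ such that $p$ splits completely in $K_N$. For these fields $K_N/k$ is unramified and $\lambda\ge p^N$.*

I do not decide whether $\lambda=0$ for all non-split $p$.

### Method

If Theorem A fails, the class number formula forces certain elliptic units to be high powers. We reduce these units at an inert prime and contradict the equidistribution theorem of Cornut and Vatsal.

Reduction at inert primes, the use of Ratner's theorems, and the separate treatment of the genus subgroup come from Vatsal [V] and Cornut [C]. The passage to a bounded subgroup when $r\ne p$ goes back to Washington. The quaternionic description of modular forms mod $\ell$ is Serre's [Se]. Discrete logarithms of modular units at supersingular points also appear in [DHRV].

## 2. Elliptic units

Fix $k\subset\mathbb C$, with discriminant $d_k$ and ring of integers $\mathcal O=\mathbb Z+\mathbb Z\vartheta$. A subscript $q$ denotes $\otimes\mathbb Z_q$, and a hat denotes $\otimes\widehat{\mathbb Z}$. For $t\in\widehat k^\times$, let $[t]\in\mathrm{Gal}(k^{\rm ab}/k)$ be the inverse of its Artin symbol.

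We use three classical facts about the discriminant $\Delta$ of lattices $\mathfrak a,\mathfrak b\subset k$ (see [L]).

**(Δ1)** We have $\Delta(c\mathfrak a)=c^{-12}\Delta(\mathfrak a)$ and $\prod_{[\mathfrak a:\mathfrak b]=p}\Delta(\mathfrak b)=(-1)^{p-1}p^{-12p}\Delta(\mathfrak a)^{p+1}$.

**(Δ2)** The quotient $\Delta(\mathfrak b)/\Delta(\mathfrak a)$ lies in $k^{\rm ab}$, and $[t]$ sends it to $\Delta(t\mathfrak b)/\Delta(t\mathfrak a)$. It is a unit outside $p$ if $\mathfrak b\subset\mathfrak a$ has $p$-power index.

**(Δ3)** Kronecker's limit formula: near $z=0$,
$$\sum_{0\ne x\in\mathfrak a}|x|^{-2z}=-1-\tfrac{z}{12}\log|\Delta(\mathfrak a)|^2+O(z^2).$$

Let $\mathcal O_m=\mathbb Z+p^m\mathcal O$, with $p$-adic completion $\mathcal O_{m,p}$. (The index $m$ always refers to this order.) Let $H_m$ be its ring class field and $H_\infty=\bigcup H_m$. Then
$$\mathcal G:=\mathrm{Gal}(H_\infty/k)=\widehat k^\times\Big/\,k^\times\,\widehat{\mathbb Q}^\times\prod_{q\ne p}\mathcal O_q^\times .$$
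The extension $K/k$ is unramified outside $p$, and complex conjugation inverts the torsion-free group $\Gamma$. Hence $K\subset H_\infty$.

For large $m$ we have $\mathrm{Gal}(H_\infty/H_m)=\mathcal O_{m,p}^\times/\mathbb Z_p^\times\cong\mathbb Z_p$, and each of these groups has index $p$ in the previous one. So $W=\mathrm{Gal}(H_\infty/K)$ is finite and is the torsion subgroup of $\mathcal G$. Moreover there is an integer $m_0$ such that, for large $n$,
$$\mathrm{Gal}(H_\infty/K_n)=W\times \mathrm{Gal}(H_\infty/H_m),\qquad m=n+m_0 .$$
**In Sections 2–5, $n$ is large and $m=n+m_0$.**

Let $S$ be the set of primes $q\ne p$ dividing $d_k$. Choose a uniformiser $\varpi_q$ of $k_q$ for each $q\in S$, and put $\varpi_T=\prod_{q\in T}\varpi_q$ for $T\subset S$.

**Lemma 1.** *There are idèles $w_1=1,\dots,w_J$ such that the $[w_i\varpi_T]$ list each element of $W$ exactly once, and $(w_i/w_j)_p\notin k^\times\mathbb Q_p^\times$ for $i\ne j$.*

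*Proof.* Let $\mathcal G'\subset\mathcal G$ be the image of the idèles with $t_p\in k^\times\mathbb Q_p^\times$. It is also the image of those with $t_p=1$.

Suppose an idèle with $t_p=1$ lies in $\alpha\widehat{\mathbb Q}^\times\prod_{q\neq p}\mathcal O_q^\times$, with $\alpha\in k^\times$. Its $p$-component shows that $\alpha\in\mathbb Q^\times$. Thus $\mathcal G'\cong\bigoplus_{q\ne p}k_q^\times/\mathbb Q_q^\times\mathcal O_q^\times$.

The summands are $\mathbb Z$, $0$ or $\mathbb Z/2$ according as $q$ is split, inert or ramified. So $W\cap\mathcal G'$ consists of the distinct elements $[\varpi_T]$. Any idèles representing $W/(W\cap\mathcal G')$ will do. ∎

Define
$$\eta_n=\prod_{w\in W}\bigl(\Delta(\mathcal O_m)/\Delta(\mathcal O)\bigr)^w\in K_n^\times .$$
It is a unit outside $p$. It is real, because complex conjugation preserves $\mathcal O_m$, $\mathcal O$ and $W$.

Let $\sigma$ be a topological generator of $\Gamma$. Choose $e\ge1$ such that all primes above $p$ are totally ramified in $K/K_e$, and put $\rho=\sigma^{p^e}$. Then $\rho$ fixes the primes above $p$, so
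$$\varepsilon_n=\eta_n^{\rho-1}$$
is a unit. Since $\mathrm{Gal}(K/\mathbb Q)$ is pro-dihedral, all roots of unity of $K$ lie in $K_1$. In particular $\rho$ fixes them.

## 3. The class number formula

Let $G_n=\mathrm{Gal}(K_n/k)$, let $C$ be its subgroup of order $p$, and put $\varphi_n=(p-1)p^{n-1}$. Define the $G_n$-equivariant map
$$\mathcal L:K_n^\times\to\mathbb R[G_n],\qquad \mathcal L(x)=\sum_{g\in G_n}\log|x^g|^2\,g^{-1}.$$
Let $\Lambda_n$ be the image of the units.

Let $\zeta$ be a primitive $p^n$-th root of unity. Define $\pi:\mathbb R[G_n]\to\mathbb R\otimes\mathbb Z[\zeta]$ by $\sigma\mapsto\zeta$. Its kernel is $\mathbb R[G_n]^C$. By Dirichlet's unit theorem, $M_n=\pi(\Lambda_n)$ is a full lattice, hence a projective $\mathbb Z[\zeta]$-module of rank one. So
$$\mathbb Z[\zeta]\,\pi\mathcal L(\varepsilon_n)=\mathfrak c_nM_n$$
for an ideal $\mathfrak c_n\subset\mathbb Z[\zeta]$.

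**Lemma 2.** *We have $\mathrm N\mathfrak c_n=24^{\varphi_n}\,p^{b_n}\,h_n/h_{n-1}$ for an integer $b_n\ge0$.*

*Proof.* Let $\psi$ be a faithful character of $G_n$, viewed on $\widehat k^\times/k^\times\widehat{\mathcal O}_m^\times$ through $t\mapsto[t]$. It is nontrivial on $\mathcal O_{m-1,p}^\times$ and ramified at every prime above $p$. Write $\|t\|=\mathrm N(t\mathcal O)$. Its Hecke $L$-function is
$$L(z,\psi)=\sum_{t\in(\widehat k^\times\cap\widehat{\mathcal O}_m)/\widehat{\mathcal O}_m^\times}\psi(t)\|t\|^{-z}.$$
Indeed, the Euler factors agree away from $p$. The non-units of $\mathcal O_{m,p}$ form the set $p\mathcal O_{m-1,p}$, which is stable under $\mathcal O_{m-1,p}^\times$. Their contribution cancels, so the factor at $p$ is $1$.

Let $y$ run over representatives of $\widehat k^\times/k^\times\widehat{\mathcal O}_m^\times$. Writing $t=xy^{-1}$ and using $\mathcal O_m^\times=\{\pm1\}$, we get
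$$2L(z,\psi)=\sum_y\psi(y)^{-1}\|y\|^{z}\sum_{0\ne x\in y\mathcal O_m}|x|^{-2z}.$$
By (Δ3), $L(0,\psi)=0$ and
$$-24L'(0,\psi)=\sum_y\psi(y)^{-1}\log\bigl(\|y\|^{12}|\Delta(y\mathcal O_m)|^2\bigr).$$
The same sum with $\mathcal O$ in place of $\mathcal O_m$ is zero, because $\psi$ is ramified. Subtracting it and applying (Δ2) gives $\psi(\mathcal L(\eta_n))=-24L'(0,\psi)$.

The product of $|\psi(\rho)-1|$ over the faithful $\psi$ is $p^{p^e}$. The fields $K_n$ and $K_{n-1}$ have the same roots of unity. Write $[\,:\,]$ for the generalised index of lattices and $R_n$ for the regulator of $K_n$. The analytic class number formula gives
$$[\mathbb Z[\zeta]:\mathfrak c_nM_n]=\prod_{\psi\text{ faithful}}|\psi(\mathcal L(\varepsilon_n))|=24^{\varphi_n}p^{p^e}\frac{h_nR_n}{h_{n-1}R_{n-1}}.\tag{1}$$

Next, $R_n=[I_n:\Lambda_n]$, where $I_n\subset\mathbb Z[G_n]$ is the augmentation ideal. Identify $\mathbb R[G_{n-1}]$ with $\ker\pi$ by sending each group element to the sum of its lifts. Then $I_n\cap\ker\pi=I_{n-1}$, and $\pi(I_n)=(\zeta-1)$ has index $p$ in $\mathbb Z[\zeta]$.

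Also $\Lambda_n\cap\ker\pi=\Lambda_n^C$ contains $\Lambda_{n-1}$. The quotient embeds in $H^1$ of $C$ with coefficients in the roots of unity, so its order $t_n$ is $1$ or $p$. Multiplicativity of the index gives
$$[\mathbb Z[\zeta]:M_n]=p\,t_n\,R_n/R_{n-1}.\tag{2}$$
Divide (1) by (2). The exponent $b_n=p^e-1-v_p(t_n)$ is nonnegative because $e\geq1$. ∎

Now fix a prime $r$, possibly equal to $p$, and put
$$a=v_r(24)+1.$$
We choose an integer $s\geq 1$, a cyclic group $\langle\gamma\rangle$ of order $p^s$, and a finite set $\Xi\subset\mathbb Z_r[\langle\gamma\rangle]$, as follows.

* If $r=p$, let $s=2$ and $\Xi=\{(\gamma^p-1)(\gamma-1)\}$.
* If $r\ne p$, choose $s$ so that the primes above $r$ are inert in $\mathbb Q(\mu_{p^\infty})/\mathbb Q(\mu_{p^s})$. Let $\Xi$ be the set of primitive idempotents belonging to the faithful characters of $\langle\gamma\rangle$.

In both cases $\Xi$ lies in the augmentation ideal.

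Put $\beta_j=1+jp^{m-s}\vartheta\in k_p^\times$. For $m\ge2s$, the map $j\mapsto\beta_j$ is an isomorphism $\mathbb Z/p^s\to\mathcal O_{m-s,p}^\times/\mathcal O_{m,p}^\times$. We identify $\langle\gamma\rangle$ with the subgroup of order $p^s$ of $G_n$ by $\gamma^j\mapsto[\beta_j]$.

**Proposition 3.** *Suppose that $r=p$ and $\mu>0$, or that $r\ne p$ and $v_r(h_n)>v_r(h_{n-1})$ for infinitely many $n$. Then some $\xi\in\Xi$ kills the class of $\eta_n$ in $K_n^\times/(K_n^\times)^{r^a}$ for infinitely many $n$.*

*Proof. Case $r=p$.* Iwasawa's formula gives $v_p(h_n/h_{n-1})\ge\varphi_n$ for large $n$. Since $p$ is totally ramified in $\mathbb Z[\zeta]$, Lemma 2 gives $p^a\mid\mathfrak c_n$. Hence
$$\mathcal L(\varepsilon_n)\in p^a\Lambda_n+\Lambda_n^C .$$
As $\gamma^p$ generates $C$, the unit $\varepsilon_n^{\gamma^p-1}$ is a $p^a$-th power times a root of unity. So $(\gamma^p-1)(\rho-1)^2$ kills $\eta_n$ modulo $p^a$-th powers.

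For large $n$ we have $\gamma=\rho^c$ with $p^a\mid c$. Since $\rho^c-1\equiv c(\rho-1)$ modulo $(\rho-1)^2$, the element $\gamma-1$ lies in the ideal $(p^a,(\rho-1)^2)$. The claim follows.

*Case $r\ne p$.* Let $v_r(h_n)>v_r(h_{n-1})$. Since $r$ is unramified in $\mathbb Z[\zeta]$, Lemma 2 gives a prime $\mathfrak r\mid r$ with $\mathfrak r^a\mid\mathfrak c_n$.

The completion $\mathbb Z[\zeta]_{\mathfrak r}$ is a direct factor of $\mathbb Z_r[G_n]$. By the choice of $s$, its idempotent $\xi$ belongs to $\Xi$. The map $\pi$ identifies $\xi(\Lambda_n\otimes\mathbb Z_r)$ with $(M_n)_{\mathfrak r}$. Hence $\xi\mathcal L(\varepsilon_n)\in r^a(\Lambda_n\otimes\mathbb Z_r)$.

The idempotent $\xi$ kills the roots of unity, so it kills $\varepsilon_n$ modulo $r^a$-th powers. It then kills $\eta_n$ too, because $\rho-1$ is invertible in $\mathbb Z[\zeta]_{\mathfrak r}$. Since $\Xi$ is finite, one $\xi$ occurs infinitely often. ∎

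## 4. A function on a definite quaternion algebra

Choose a prime $\ell\nmid 6p$ with $\ell\equiv-1\pmod{r^a|d_k|}$. It is inert in $k$. Since $k_\ell^\times=\mathbb Q_\ell^\times\mathcal O_\ell^\times$, the prime $\ell\mathcal O$ splits completely in $H_\infty$, and we may take $(w_i)_\ell=1$ in Lemma 1.

Fix a prime $\mathfrak L\mid\ell$ of $\overline{\mathbb Q}$ and a surjective homomorphism
$$\operatorname{ind}:\mathbb F_{\ell^2}^\times\to\mathbb Z/r^a .$$

Let $E/\overline{\mathbb Q}$ be an elliptic curve with $E(\mathbb C)\cong\mathbb C/\mathcal O$. It has good reduction $\bar E$ at $\mathfrak L$. Choose an invariant differential $\omega$ with nonzero reduction $\bar\omega$, and write its period lattice as $\Omega\mathcal O$.

By Deuring's theorems, $\bar E$ is supersingular, and $\mathrm{End}(\bar E)$ is a maximal order in the quaternion algebra $B\supset k$ ramified exactly at $\ell$ and $\infty$. For $q\ne\ell$, the Tate module $T_q\bar E$ is $\mathcal O_q$. This identifies $B_q$ with $\mathrm{End}_{\mathbb Q_q}(k_q)$, where $k_q$ acts by multiplication.

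Let $\mathcal R$ be the maximal order of $B_\ell$. The action on $\bar\omega$ gives a ring homomorphism $\tau:\mathcal R\to\mathbb F_{\ell^2}$ extending reduction on $\mathcal O_\ell$.

Call a lattice $\mathfrak a\subset k$ *admissible* if $\mathfrak a_\ell=\mathcal O_\ell$. The group $\widehat B^\times$ acts on admissible lattices through its components away from $\ell$.

**Lemma 4.** *For admissible $\mathfrak a$, the number $\Delta(\mathfrak a)/\Delta(\mathcal O)$ is a unit at $\mathfrak L$, and its reduction $D(\mathfrak a)$ lies in $\mathbb F_{\ell^2}^\times$. For $b\in B^\times\cap\mathcal R^\times$,*
$$D(b\mathfrak a)=\tau(b)^{-12}D(\mathfrak a).$$

*Proof.* Let $(E_{\mathfrak a},\omega_{\mathfrak a})$ have period lattice $\Omega\mathfrak a$. The identity of $\mathbb C$ induces a prime-to-$\ell$ quasi-isogeny $i_{\mathfrak a}:E\to E_{\mathfrak a}$. It pulls $\omega_{\mathfrak a}$ back to $\omega$ and identifies $T_qE_{\mathfrak a}$ with $\mathfrak a_q$.

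So $\omega_{\mathfrak a}$ has nonzero reduction, the quotient of discriminants is a unit, and
$$D(\mathfrak a)=\Delta(\bar E_{\mathfrak a},\bar\omega_{\mathfrak a})/\Delta(\bar E,\bar\omega).$$
By (Δ2), the decomposition group $[\mathbb Q_\ell^\times\mathcal O_\ell^\times]$ fixes $\Delta(\mathfrak a)/\Delta(\mathcal O)$. Hence $D(\mathfrak a)\in\mathbb F_{\ell^2}$.

The prime-to-$\ell$ quasi-isogeny $\bar i_{b\mathfrak a}\circ b\circ\bar i_{\mathfrak a}^{-1}:\bar E_{\mathfrak a}\to\bar E_{b\mathfrak a}$ is bijective on every $T_q$ with $q\ne\ell$. It is therefore an isomorphism. It pulls $\bar\omega_{b\mathfrak a}$ back to $\tau(b)\bar\omega_{\mathfrak a}$. The formula follows because $\Delta$ has weight $12$. ∎

For $g\in\widehat B^\times$ with $g_\ell\in\mathcal R^\times$, put
$$\Phi(g)=\operatorname{ind}\bigl(\tau(g_\ell)^{12}D(g\mathcal O)\bigr).$$
The group $B^\times$ contains elements of every valuation at $\ell$. So, by Lemma 4, $\Phi$ extends uniquely to a function $B^\times\backslash\widehat B^\times\to\mathbb Z/r^a$. It is right invariant under $\prod_{q\ne\ell}\mathrm{GL}(\mathcal O_q)$, and
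$$\Phi(gc)=\Phi(g)+12\operatorname{ind}\tau(c)\qquad(c\in\mathcal R^\times).\tag{3}$$

Let $\mathcal A$ be the module of functions $B^\times\backslash\widehat B^\times\to\mathbb Z/r^a$ that are right invariant under some open subgroup. The group $\widehat B^\times$ acts on it by right translation. Let $\widehat B^1$ be the kernel of the reduced norm $\mathrm{nrd}$. Let $\mathcal A_0\subset\mathcal A$ consist of the $\widehat B^1$-invariant functions. Left and right invariance are equivalent here, since $\widehat B^1$ is normal.

**Lemma 5.**

*(a) $\Phi\notin\mathcal A_0$.*

*(b) Let $q\ne\ell$, and let $L'\subset L\subset k_q$ be lattices with $[L:L']=q$. An element of $\mathcal A/\mathcal A_0$ fixed by $\mathrm{SL}(L)$ and $\mathrm{SL}(L')$ is zero.*

*Proof.* (a) The norm-one elements $c\in\mathcal O_\ell^\times$ reduce onto the $(\ell-1)$-th powers in $\mathbb F_{\ell^2}^\times$. For these $c$, the last term of (3) takes the value $12(\ell-1)\equiv-24$. This is nonzero modulo $r^a$.

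(b) The two groups generate $\mathrm{SL}_2(\mathbb Q_q)$. If the class of $f$ is fixed by this group, then $g\mapsto gf-f$ is a homomorphism $\mathrm{SL}_2(\mathbb Q_q)\to\mathcal A_0$. It is zero, because $\mathrm{SL}_2(\mathbb Q_q)$ is perfect. By strong approximation, $B^1\,\mathrm{SL}_2(\mathbb Q_q)$ is dense in $\widehat B^1$. Hence $f\in\mathcal A_0$. ∎

Use the basis $(1,\vartheta)$ of $k_p$ to write $B_p=M_2(\mathbb Q_p)$, and set
$$u(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad d_m=\begin{pmatrix}1&0\\0&p^m\end{pmatrix}.$$
Let $\gamma$ act as $u(p^{-s})$ on vectors fixed by $u(\mathbb Z_p)$. For $\xi=\sum_j c_j\gamma^j$, define
$$f_\xi=\xi\prod_{q\in S}(1+\varpi_q)\,\Phi,\qquad\text{so that}\qquad f_\xi(x)=\sum_{j,\,T}c_j\,\Phi\bigl(x\,u(jp^{-s})\varpi_T\bigr).$$

**Proposition 6.** *For every $\xi\in\Xi$, we have $f_\xi\notin\mathcal A_0$.*

*Proof.* We work in $\mathcal A/\mathcal A_0$. Let $q\in S$. If $v$ is fixed by $\mathrm{SL}(\mathcal O_q)$ and $(1+\varpi_q)v=0$, then $v$ is also fixed by $\mathrm{SL}(\varpi_q\mathcal O_q)$. So $v=0$ by Lemma 5(b).

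Operators at different primes commute. By Lemma 5(a) and induction, the class $v$ of $\prod_{q\in S}(1+\varpi_q)\Phi$ is therefore nonzero. It is fixed by $\mathrm{GL}_2(\mathbb Z_p)$. Suppose that $\xi v=0$. Put $L_i=\mathbb Z_p+\mathbb Z_pp^{-i}\vartheta$.

*Case $r\ne p$.* Conjugation by $\mathrm{diag}(1,c)$, for $c\in\mathbb Z_p^\times$, sends $\gamma$ to $\gamma^c$. These automorphisms permute $\Xi$ transitively, so every element of $\Xi$ kills $v$.

The sum of the elements of $\Xi$ is $1-\frac1p\sum_{j=0}^{p-1}\gamma^{jp^{s-1}}$. Hence $u(1/p)$ fixes $v$. The group generated by $u(1/p)$ and $\mathrm{SL}(L_0)$ contains the elementary matrices generating $\mathrm{SL}(L_1)$. Lemma 5(b) gives $v=0$, a contradiction.

*Case $r=p$.* Replace $v$ by a nonzero multiple killed by $p$. Modulo $p$ we have $\xi=(\gamma-1)^{p+1}$. This divides $(\gamma-1)^{p^2-1}=\sum_{j=0}^{p^2-1}\gamma^j$, so the latter sum kills $v$.

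For a lattice $L=gL_0$, put $v_L=gv$. Constant functions lie in $\mathcal A_0$. So (Δ1) gives
$$v_{pL}=v_L,\qquad\sum_{[L:L']=p}v_{L'}=(p+1)v_L=v_L .$$
The sublattices of index $p$ in $L_{i+1}$ are $pL_{i+2}$ and the $u(jp^{-i-1})L_i$ for $0\le j<p$. Writing $v_i=v_{L_i}$, we obtain
$$\sum_{j=0}^{p-1}u(jp^{-i-1})\,v_i=v_{i+1}-v_{i+2}.$$
Apply this with $i=0$ and then $i=1$. Since $u(p^{-2})$ fixes $v_2$ and $pv_2=0$,
$$0=\sum_{j=0}^{p^2-1}\gamma^jv=\sum_{j=0}^{p-1}u(jp^{-2})(v_1-v_2)=v_2-v_3 .$$
Thus $v_2$ is fixed by $\mathrm{SL}(L_2)$ and $\mathrm{SL}(L_3)$, so it is zero. But $v$ is a translate of $v_2$, a contradiction. ∎

## 5. Proof of Theorem A

We use the following consequence of Ratner's theorems. It is [CV, Corollary 2.10 of Theorem 2.9] for the base field $\mathbb Q$, a definite algebra, no auxiliary places, and the full group $\mathrm{Gal}(k^{\rm ab}/k)$.

**Theorem (Cornut–Vatsal).** *Let $B\supset k$ be a definite quaternion algebra over $\mathbb Q$ that is split at $p$, and let $U\subset\widehat B^\times$ be a compact open subgroup. Let $w_1,\dots,w_J\in\widehat k^\times$ satisfy $(w_i/w_j)_p\notin k^\times\mathbb Q_p^\times$ for $i\ne j$. Then, for all $x\in B_p^\times$ outside finitely many double cosets in $k^\times\backslash\widehat B^\times/U$, the set*
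$$\{(tw_1x,\dots,tw_Jx):t\in\widehat k^\times\}\subset(B^\times\backslash\widehat B^\times/U)^J$$
*is a union of fibres of the reduced norm map to $(\mathbb Q_{>0}\backslash\widehat{\mathbb Q}^\times/\mathrm{nrd}\,U)^J$.*

**Proposition 7.** *Each $\xi\in\Xi$ kills the class of $\eta_n$ in $K_n^\times/(K_n^\times)^{r^a}$ for only finitely many $n$.*

*Proof.* Suppose it does so for infinitely many $n$. We show that $f_\xi\in\mathcal A_0$, contradicting Proposition 6. Modulo $r^a$, write $\xi=\sum c_j\gamma^j$ with $c_j\in\mathbb Z$ and $\sum c_j=0$.

*Step 1: reduction at $\mathfrak L$.* We have
$$\beta_j\mathcal O_{m,p}=\mathbb Z_p\beta_j+\mathbb Z_pp^m\vartheta=d_mu(jp^{-s})\mathcal O_p,\qquad\beta_j\mathcal O_p=\mathcal O_p .$$
Let $t\in\widehat k^\times$ have $t_\ell\in\mathcal O_\ell^\times$. By (Δ2) and Lemma 1,
$$(\eta_n^\xi)^{[t]}=\prod_{i,\,T,\,j}\left(\frac{\Delta\bigl(tw_id_mu(jp^{-s})\varpi_T\mathcal O\bigr)}{\Delta(\mathcal O)}\right)^{c_j}.$$
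Here we replaced the denominators by $\Delta(\mathcal O)$. This is allowed because they do not depend on $j$ and $\sum c_j=0$.

The left side is an $r^a$-th power in $K_n$, and the residue field of $K_n$ at $\mathfrak L$ is $\mathbb F_{\ell^2}$. Reduce and apply $\operatorname{ind}$. The terms involving $\tau(t_\ell)$ cancel, again because $\sum c_j=0$. We get
$$\sum_{i=1}^Jf_\xi(tw_id_m)=0.\tag{4}$$
Multiplying $t$ by a power of $\ell\in k^\times$ shows that (4) holds for all $t\in\widehat k^\times$.

Put $\xi^*=\sum c_j\gamma^{-j}$. Since $\eta_n$ is real, $\eta_n^{\xi^*}$ is the complex conjugate of $\eta_n^\xi$. So (4) also holds for $\xi^*$.

*Step 2: equidistribution.* Choose $U$ fixing $f_\xi$, $f_{\xi^*}$ and the lattice $\mathcal O_p$. The double cosets $k^\times d_mU$ are distinct, because the lattices $d_m\mathcal O_p=\mathcal O_{m,p}$ have distinct multiplier rings. So we can fix one $m$ for which (4) holds and the Cornut–Vatsal theorem applies to $x=d_m$.

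Let $g\in\widehat B^1$ and $t\in\widehat k^\times$. The tuple $(gtd_m,tw_2d_m,\dots,tw_Jd_m)$ has the same reduced norms as $(tw_id_m)_i$. It therefore has the same double cosets as $(t'w_id_m)_i$ for some $t'$. Subtracting (4) for $t$ from (4) for $t'$ gives
$$f_\xi(gtd_m)=f_\xi(td_m).$$
The same holds for $\xi^*$. Hence both functions are $\widehat B^1$-invariant on the set $Y=B^\times\widehat B^1\widehat k^\times d_m$.

*Step 3: the complement of $Y$.* Let $\chi=\prod_q\chi_q$ be the quadratic character of $\widehat{\mathbb Q}^\times$ attached to $k$. Its kernel is $\mathbb Q_{>0}\,\mathrm N(\widehat k^\times)$, and $\mathrm{nrd}(B^\times)=\mathbb Q_{>0}$. So $Y$ is one of the two fibres of $\chi\circ\mathrm{nrd}$.

Define $\delta\in\widehat B^\times$ as follows. Let $\delta_p=\mathrm{diag}(1,-1)$, let $\delta_q$ be the conjugation of $k_q$ for $q\in S$, and let $\delta_q=1$ elsewhere. Since $k$ is imaginary,
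$$\chi(\mathrm{nrd}\,\delta)=\prod_{q\mid pd_k}\chi_q(-1)=-1 .$$
Thus $\widehat B^\times=Y\cup Y\delta$.

Now $\delta u(x)=u(-x)\delta$, and $\delta$ preserves each lattice $\varpi_T\mathcal O$. Therefore $f_\xi(x\delta)=f_{\xi^*}(x)$. By Step 2, $f_\xi$ is $\widehat B^1$-invariant on $Y\delta$ too. So $f_\xi\in\mathcal A_0$. ∎

*Proof of Theorem A.* Propositions 3 and 7 with $r=p$ give $\mu=0$. With $r\ne p$, they show that the nonnegative integers $v_r(h_n)$ are eventually non-increasing. They are therefore eventually constant. ∎

## 6. Proof of Theorem B

By Iwasawa's theory of adjoints [W, §15.5], the Pontryagin dual of $A_\infty$ is a finitely generated torsion $\mathbb Z_p[[\Gamma]]$-module with invariants $\lambda,\mu$ and no nonzero finite submodule. Since $\mu=0$, it is free of rank $\lambda$ over $\mathbb Z_p$. This proves the first assertion.

Now let $p$ be odd and non-split. We adapt the argument of Greenberg, Gerth and Gras. If $p=3$ and $k=\mathbb Q(\sqrt{-3})$, all $A_n$ are trivial [W, Theorem 10.4].

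Otherwise $\mathcal O^\times$ has order prime to $p$, so every class in $A_n^{G_n}$ contains an invariant ideal. Thus $A_n^{G_n}$ is generated by the image of $A_0$ and the $p$-class of $\Pi_n$, the product of the primes of $K_n$ above $p$. Only one prime of $k$ ramifies in $K$, so the Chevalley–Herbrand formula gives $|A_n^{G_n}|\le|A_0|$.

For $n'\ge n\ge e$, the ideal $\Pi_n$ extends to $\Pi_{n'}^{p^{n'-n}}$. Its $p$-class is trivial once $p^{n'-n}\ge|A_0|$. Hence $A_\infty^\Gamma=\varinjlim A_n^{G_n}$ is the image of $A_0$.

This finite subgroup of $(\mathbb Q_p/\mathbb Z_p)^\lambda$ has rank at most $\lambda$. It is nonzero when $\lambda>0$, because a nonzero discrete $p$-primary $\Gamma$-module has nonzero invariants. ∎

## 7. Proof of Theorem C

The construction is in the style of Yamamoto's constructions of ideal classes of given order. Put $M=p^N$.

**Choice of the field.** We find distinct primes $x_1,x_2,x_3\ne p$, with $x_2\equiv1$ and $x_3\equiv-1\pmod p$, such that
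$$a_1=px_1^M,\qquad a_2=x_2^M,\qquad a_3=x_3^M$$
all lie in one interval $[X^M,2X^M]$ and
$$x_1\nmid a_2-a_3,\qquad x_2\nmid a_1-a_3,\qquad x_3\nmid a_1-a_2.\tag{5}$$

By the prime number theorem for progressions, $\gg(X/\log X)^3$ triples satisfy the size and congruence conditions. Suppose one condition in (5) fails. Once its modulus and one other prime are fixed, the third prime lies in at most $M$ residue classes to a modulus of size $\asymp X$. So only $O((X/\log X)^2)$ triples fail (5) or repeat a prime. Suitable triples therefore exist for large $X$.

Let $\theta$ be a root of
$$a_2T^2+(a_1-a_2-a_3)T+a_3 ,$$
and put $k=\mathbb Q(\theta)$. The numbers $\sqrt{a_i}$ satisfy the strict triangle inequalities, so the discriminant is negative. The element $1-\theta$ is a root of
$$a_2T^2-(a_1+a_2-a_3)T+a_1 .$$
By (5) and the Newton polygons of these polynomials, the valuations of $\theta$ and $1-\theta$ away from $p$ are multiples of $M$.

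The first polynomial is $T^2-1$ modulo $p$. So $p=\mathfrak p\bar{\mathfrak p}$ splits, with $\theta\equiv1\pmod{\mathfrak p}$ and $\theta\equiv-1\pmod{\bar{\mathfrak p}}$. Since $\mathrm N(1-\theta)=a_1/a_2$, we have $v_{\mathfrak p}(1-\theta)=1$.

**Splitting in $K_N$.** Let $\kappa:\widehat k^\times/k^\times\to\mathrm{Gal}(K_N/k)\cong\mathbb Z/M$ be the reciprocity map. It is unramified outside $p$ and trivial on $\widehat{\mathbb Q}^\times$. On $k_p^\times=\mathbb Q_p^\times\times\mathbb Q_p^\times$ it therefore has the form $(y,y')\mapsto\kappa_{\mathfrak p}(y/y')$.

Reciprocity for $\theta$ and $1-\theta$ gives
$$\kappa_{\mathfrak p}(\theta/\bar\theta)=0,\qquad\kappa_{\mathfrak p}\bigl((1-\theta)/(1-\bar\theta)\bigr)=0 .$$
As $\theta\bar\theta=a_3/a_2$ is an $M$-th power and $M$ is odd, the first equation gives $\kappa_{\mathfrak p}(\theta)=0$.

In $k_{\mathfrak p}=\mathbb Q_p$, the element $\theta$ topologically generates $1+p\mathbb Z_p$, and $(1-\theta)/(1-\bar\theta)$ is a uniformiser. Hence $\kappa_{\mathfrak p}=0$, and $p$ splits completely in $K_N$.

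In particular $K_N/k$ is unramified, so $p^N\mid h_0$. The fields constructed for larger $N$ also work for the given $N$, and their class numbers are unbounded. So there are infinitely many of them.

**The bound on $\lambda$.** This is the standard inertia argument (cf. [O], [G2]). Let $\widetilde F$ be the compositum of the $\mathbb Z_p$-extensions of $F=K_N$. Since $F$ has $p^N$ complex places, $\mathrm{Gal}(\widetilde F/F)$ has $\mathbb Z_p$-rank at least $p^N+1$.

Each completion of $F$ above $p$ is $\mathbb Q_p$, so the corresponding inertia group is a quotient of $\mathbb Z_p$. Its image in $\mathrm{Gal}(K/F)$ is infinite, so it meets $\mathrm{Gal}(\widetilde F/K)$ trivially. Thus $\widetilde F/K$ is an unramified abelian extension of $\mathbb Z_p$-rank at least $p^N$, and $\lambda\ge p^N$. ∎
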